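\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\title{Universal law of open channels in long Anderson wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\UM}{{\mathbb U}}
\newcommand{\EE}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Dd}{{\cal D}}
\newcommand{\Gg}{{\cal G}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Ss}{{\cal S}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Zz}{{\cal Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\nul}{{\bf 0}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

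\begin{document}

\maketitle

\begin{abstract}
The Anderson model on a strip or bar of fixed cross-section is connected to two leads. In a long sample the mean conductance is carried by exponentially rare configurations with an open transmission channel. The sharp asymptotics of the probability of $k$ open channels is determined. The limit law of their transmission eigenvalues is explicit and does not depend on the disorder, the energy, the width or the leads. This proves the maximal fluctuations of Pendry, MacKinnon and Roberts for wires with absolutely continuous disorder of any strength, and shows that the Fano factor converges to $3/4$, with or without time reversal invariance.
\end{abstract}

\section{Introduction}

A disordered wire made of $N$ slices with $L$ sites each has the Hamiltonian
\begin{equation}
\label{eq-H}
H^N\;=\;
\begin{pmatrix}
A+V_1 & \one & & \\
\one & A+V_2 & \ddots & \\
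& \ddots & \ddots & \one \\
& & \one & A+V_N
\end{pmatrix}\;.
\end{equation}
Here $A=A^*$ is a fixed $L\times L$ matrix whose non-zero off-diagonal entries are the edges of a connected graph. The $V_n$ are diagonal. Their entries are independent and identically distributed real random variables with a bounded density and finite moments of all orders. We set $\beta=1$ if $A$ is real, and $\beta=2$ if the product of the entries of $A$ along some cycle is not real. Up to a gauge transformation there is no other case.

Fix an energy $E\in\RR$. The leads enter through their self-energies $Z_-$ and $Z_+$. These are arbitrary complex $L\times L$ matrices, symmetric if $\beta=1$, for which $\IM Z_\pm=\frac{1}{2\imath}(Z_\pm-Z_\pm^*)$ is positive semi-definite of rank $p_\pm\geq1$. This includes point contacts as well as clean leads with evanescent modes. The Green's function and the transmission matrix are
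\begin{equation}
\label{eq-t}
\Gg=\bigl(H^N-E-Z_-\otimes|1\rangle\langle1|-Z_+\otimes|N\rangle\langle N|\bigr)^{-1},
\qquad
t=2\,(\IM Z_+)^{\frac12}\,\Gg_{N,1}\,(\IM Z_-)^{\frac12}\,.
\end{equation}
The eigenvalues $1\geq\tau_1\geq\ldots\geq\tau_L\geq0$ of $t^*t$ are the transmission eigenvalues, and $g=\Tr(t^*t)$ is the Landauer conductance \cite{Bee}.

Let us say that $E$ {\sl admits $k$ elliptic channels} if $A+V$ has at least $k$ eigenvalues in $(E-2,E+2)$ for some $V$ in the support of the law of $V_1$. For a rectangular strip or bar in $\ZZ^d$ with uniform or Gaussian disorder, every interior point of the almost sure spectrum admits one elliptic channel. For a strip in $\ZZ^2$, every $E$ in the support of the single-site law admits $L$ of them.

\begin{theo}
\label{theo-one}
Suppose that $E$ admits one elliptic channel. The following holds as $N\to\infty$.

\noindent {\rm (i)} There are $C>0$ and $r_1\in(0,1)$, the latter independent of the leads, with $\EE\,g\sim C\,N^{-\frac32}\,r_1^N$.

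\noindent {\rm (ii)} For every real $q>\frac12$,
$$
\lim\;\frac{\EE\,\Tr\bigl((t^*t)^q\bigr)}{\EE\,g}
\;=\;
\lim\;\frac{\EE\,g^q}{\EE\,g}
\;=\;
\frac{\Gamma(q-\frac12)^2}{\pi\,\Gamma(q)^2}\;.
$$

\noindent {\rm (iii)} The Fano factor $\EE\sum_j\tau_j(1-\tau_j)\,/\,\EE\sum_j\tau_j$ converges to $\frac34$.

\noindent {\rm (iv)} For $0<a<1$,
$$
\lim\;\frac{\EE\;\#\{j\,|\,\tau_j>a\}}{\EE\,g}
\;=\;
\frac1\pi\int_a^1 d\tau\;\tau^{-\frac32}\;{}_2F_1\bigl(\tfrac12,\tfrac12;1;1-\tau\bigr)\;.
$$
\end{theo}

The conductance of a typical sample is exponentially small because the smallest non-negative Lyapunov exponent is positive \cite{GM,CL}. Item (ii) says that averages are not governed by typical samples, but by rare ones that transmit one channel with probability of order one. This phenomenon was put forward for general cross-sections by Pendry, MacKinnon, Pr\^etre and Roberts \cite{PMP,PMR} under the name of {\sl maximal fluctuations}. On the basis of formal transfer matrix arguments and of numerics, they asserted that all moments $\EE\,\Tr((t^*t)^q)$ have the same dependence on the length.

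For $L=1$, the power $N^{-3/2}$ and the ratios in (ii) have long been known in the diffusion approximation \cite{Pap,Abr}; see also \cite{KP,Pen}. For several channels, the asymptotics of low moments and the value $\frac34$ have been obtained within the nonlinear $\sigma$-model and the DMPK equation \cite{Zir,MMZ,Fra}. The same value arises in a model of tunneling through a single resonant level \cite{NS}. These are effective descriptions, and derivations of DMPK-type equations from a Hamiltonian involve a scaling limit \cite{BD,VV}. For \eqref{eq-H} with $L\geq2$ and fixed disorder we know of no earlier proof that the limits in (ii) exist. The main point of Theorem~\ref{theo-one} is that they are exactly universal, although there is no small parameter in the problem.

\vspace{.2cm}

Theorem~\ref{theo-one} is the first member of a hierarchy. Let $\Xi_k$ be the Harish-Chandra function of Sp$(2k,\RR)$ if $\beta=1$ and of SU$(k,k)$ if $\beta=2$. It is given by an explicit integral in Section~\ref{sec-spherical}. On the set $\{1\geq\tau_1\geq\ldots\geq\tau_k>0\}$ consider the locally finite measure
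\begin{equation}
\label{eq-mk}
m_k(d\tau)\;=\;\Xi_k(\tau)\;\mbox{vol}_k(d\tau)\;,
\qquad
\mbox{vol}_k(d\tau)\;=\;\prod_{j<l}\Bigl|\frac1{\tau_j}-\frac1{\tau_l}\Bigr|^\beta\;\prod_{j=1}^k\frac{d\tau_j}{\tau_j^2}\;.
\end{equation}

\begin{theo}
\label{theo-k}
Let $1\leq k\leq\min(p_-,p_+)$ and suppose that $E$ admits $k$ elliptic channels. There are $C_k>0$ and $r_k\in(0,1)$ such that, for every continuous $f$ with compact support in $\{\tau_k>0\}$,
\begin{equation}
\label{eq-main}
\lim_{N\to\infty}\;N^{k^2+\frac k2}\;r_k^{-N}\;\EE\,f(\tau_1,\ldots,\tau_k)\;=\;C_k\int f\,dm_k\;.
\end{equation}
The rates do not depend on the leads and satisfy $r_1>\ldots>r_k$. Moreover, for $k-1<a<k$,
\begin{equation}
\label{eq-tail}
\PP(g>a)\;\sim\;C_k\;N^{-k^2-\frac k2}\;r_k^N\;m_k\bigl(\tau_1+\ldots+\tau_k>a\bigr)\;.
\end{equation}
\end{theo}

Thus the tail of the conductance distribution has a universal shape between consecutive integers, and its decay rate jumps at the integers. A cut-off at $g=1$ had been predicted from the DMPK equation \cite{MWGG}. The width is fixed throughout. Nothing is claimed about cubes, nor about singular disorder.

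\vspace{.2cm}

The closest rigorous result is Bougerol's local limit theorem for random walks on semisimple groups \cite{Bou} (see \cite{Kog} for an extension). It concerns the return of a matrix product to a compact set, which is the event that all $L$ channels are open. It therefore corresponds to $k=L$, and for Theorem~\ref{theo-one} to $L=1$. From Bougerol we take the scheme of combining spherical inversion with perturbation theory for a transfer operator. For $k<L$ the product is exponentially large on the relevant event, and two further ingredients are needed. The first is an estimate that removes the closed channels from a spherical function, also on the boundary of the half-plane where degenerate leads are located (Lemma~\ref{lem-error}). The second is a Harnack inequality (Lemma~\ref{lem-harnack}). It replaces irreducibility, which may fail for bounded disorder in the presence of hyperbolic channels.

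\vspace{.2cm}

Section~\ref{sec-tools} contains the deterministic part of the proof. Section~\ref{sec-transfer} expresses the transmission eigenvalues through transfer matrices and establishes the two properties of their products that are used later. Section~\ref{sec-asym} analyzes the transfer operator and concludes with the proofs of both theorems.

\section{Spherical tools}
\label{sec-tools}

Sections~\ref{sec-moebius} and \ref{sec-spherical} recall known material. The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such constants.

\subsection{Half-planes and M\"obius action}
\label{sec-moebius}

Let $\Jj=\sm{\nul}{-\one}{\one}{\nul}$. Denote by $G_p$ the group of $2p\times2p$ matrices $h$ with $h^*\Jj h=\Jj$ and $\det h=1$, real for $\beta=1$ and complex for $\beta=2$. It is Sp$(2p,\RR)$ or a conjugate of SU$(p,p)$. Its unitary elements form a subgroup $K_p$ with normalized Haar measure $d\kappa$. They have the form $\kappa=\sm{\kappa_1}{\kappa_2}{-\kappa_2}{\kappa_1}$ with $\kappa_1\pm\imath\kappa_2$ unitary. Both groups are connected.

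Let $\UM_p$ and $\overline{\UM}_p$ be the sets of $p\times p$ matrices $W$, symmetric if $\beta=1$, with $\IM W>0$ and $\IM W\geq0$ respectively. For $h=\sm{h_1}{h_2}{h_3}{h_4}\in G_p$ one has
\begin{equation}
\label{eq-moebius}
h\cdot W=(h_1W+h_2)\,R\;,\qquad \IM(h\cdot W)=R^*\,(\IM W)\,R\;,\qquad R=(h_3W+h_4)^{-1}\;.
\end{equation}
This is a transitive action on $\UM_p$, and $K_p$ is the stabilizer of $\imath\one$. For $W\in\overline{\UM}_p$, the inverse exists for almost every element of $G_p$ and of $K_p$ by analyticity. We refer to \cite{SB} for this action, its extension to the boundary and its relation to Green's functions of block Jacobi matrices.

For $W\in\overline{\UM}_p$ set $\varrho=(\one+\imath W)(\one-\imath W)^{-1}$. Let $\tau(W)=(\tau_1\geq\ldots\geq\tau_p)$ be the eigenvalues of
\begin{equation}
\label{eq-tau}
\one-\varrho^*\varrho\;=\;4\,\bigl((\one-\imath W)^{-1}\bigr)^*\,(\IM W)\,(\one-\imath W)^{-1}\;.
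\end{equation}
We always write $\tau_j=\cosh(x_j)^{-2}$ with $0\leq x_1\leq\ldots\leq x_p\leq\infty$. The group $K_p$ acts by $\varrho\mapsto U\varrho\,U'$ with unitaries $U,U'$, where $U'=U^t$ for $\beta=1$. Hence $\tau$ is $K_p$-invariant, and the singular value decomposition (in Takagi's form for $\beta=1$) gives
$$
W\;=\;\kappa\cdot\imath D\;,\qquad \kappa\in K_p\;,\qquad D=\diag(e^{-2x_1},\ldots,e^{-2x_p})\;.
$$
For finite $x$ one has $\imath D=a_x\cdot\imath\one$ with $a_x=\diag(e^{-x},e^x)$. Thus for $W=h\cdot\imath\one$ the numbers $e^{\pm x_j}$ are the singular values of $h$.

Let $B_p$ be the subgroup with $h_3=\nul$ and $h_1$ lower triangular. Let $\Nn_p$ be the subgroup with $h_2=\nul$ and $h_1$ upper triangular with unit diagonal. Then $B_p$ is a minimal parabolic subgroup, $G_p=B_pK_p$, and $K_p\cap B_p\Nn_p$ is open and of full measure in $K_p$. Note that $\bar n\mapsto a_x^{-1}\bar n\,a_x$ multiplies the off-diagonal entries of $\bar n\in\Nn_p$ by the factors
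\begin{equation}
\label{eq-contract}
e^{x_j-x_l}\;\leq\;1\quad(j<l)\;,\qquad\qquad e^{-x_j-x_l}\;\leq\;1\;.
\end{equation}

For $k\leq p$ we embed $G_k$ into $G_p$ by letting it act on the first $k$ channels. Then $B_pG_k$ is a parabolic subgroup. Let $[W]_k$ be the upper left $k\times k$ block of $W$. Block multiplication shows that, for $h\in G_k$, $b\in B_p$, $\bar n\in\Nn_p$ and $W'\in\UM_k$,
\begin{equation}
\label{eq-blocks}
\begin{aligned}
{}[h\cdot W]_k&=h\cdot[W]_k\;, &\qquad h\cdot(W'\oplus\nul)&=(h\cdot W')\oplus\nul\;,\\
[b\cdot W]_k&=b'\cdot[W]_k\;, &\qquad \bar n\cdot(W'\oplus\nul)&=(\bar n'\cdot W')\oplus\nul\;.
\end{aligned}
\end{equation}
Here $b'\in B_k$ and $\bar n'\in\Nn_k$ depend only on $b$ and $\bar n$, and $b'$ stays bounded if $b$ does.

\subsection{Spherical functions}
\label{sec-spherical}

Set $\Delta_j(W)=\det[\IM W]_j$ and $\Delta_0=1$. For $s\in\CC^p$ define
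$$
\Delta^s(W)\;=\;\prod_{j}\Bigl(\frac{\Delta_j(W)}{\Delta_{j-1}(W)}\Bigr)^{s_j/2}\;,
\qquad
\Phi^p_s(W)\;=\;\int_{K_p}d\kappa\;\Delta^s(\kappa\cdot W)\;.
$$
A vector $s\in\CC^k$ with $k<p$ is always extended by zeros. Then $\Delta^s(W)$ depends only on $[W]_k$ and is defined as soon as $\Delta_k(W)>0$. Let $\chi_s(b)=\prod_j|b_{jj}|^{s_j}$, the product running over the diagonal of the upper left block of $b\in B_p$. By \eqref{eq-moebius},
\begin{equation}
\label{eq-equiv}
\Delta^s(b\cdot W)\;=\;\chi_s(b)\,\Delta^s(W)\;.
\end{equation}

The function $\Phi^p_s$ depends only on $\tau(W)$. On $\UM_p$ it is Harish-Chandra's spherical function with parameter
$$
\lambda\;=\;\rho-s\;,\qquad\qquad\rho_j\;=\;1+\beta(j-1)\;.
$$
The $p^2$ positive roots $\alpha$ are $2e_j$ with multiplicity $1$, and $e_l\pm e_j$ for $j<l$ with multiplicity $\beta$. The function in \eqref{eq-mk} is $\Xi_k=\Phi^k_\rho$, which is bounded by $1$. In particular,
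\begin{equation}
\label{eq-Xi1}
\Xi_1(\tau)\;=\;\int_0^{2\pi}\frac{d\theta}{2\pi}\;\frac{\sqrt\tau}{|1+e^{\imath\theta}\sqrt{1-\tau}\,|}
\;=\;\sqrt\tau\;\,{}_2F_1\bigl(\tfrac12,\tfrac12;1;1-\tau\bigr)\;.
\end{equation}

The following four facts about $\Phi^p_s$ on $\UM_p$ will be used. Item (S2) is \cite[Theorem~3.4]{NPP}. The others are due to Harish-Chandra and Gindikin--Karpelevich, see \cite[Chapter~IV]{Hel} and \cite[Chapters~4 and 6]{GV}.

\vspace{.2cm}

\noindent (S1) $\Phi^p_s$ is invariant under permutations and sign changes of the $\lambda_j$.

\vspace{.1cm}

\noindent (S2) For fixed real $\lambda$ with $0\leq\lambda_1\leq\ldots\leq\lambda_p$, uniformly in $x$,
$$
\Phi^p_s\;\asymp\;e^{-s\cdot x}\prod_{\alpha>0,\;\alpha\cdot\lambda=0}(1+\alpha\cdot x)\;.
$$

\noindent (S3) If $0<\lambda_1<\ldots<\lambda_p$, then $e^{s\cdot x}\,\Phi^p_s\to{\bf c}_p(\lambda)$ as $\min_{\alpha>0}\alpha\cdot x\to\infty$, where
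$$
{\bf c}_p(\lambda)\;=\;C\;\prod_j\frac{\Gamma(\frac{\lambda_j}2)}{\Gamma(\frac{\lambda_j+1}2)}\;
\prod_{j<l}\;\prod_\pm\;\frac{\Gamma(\frac{\lambda_l\pm\lambda_j}2)}{\Gamma(\frac{\lambda_l\pm\lambda_j+\beta}2)}\;.
$$

\noindent (S4) Call $f(\tau)$ a {\sl test function} if it defines a smooth compactly supported function on $\UM_p$, or if $p=1$ and $f=\tau^q$ with $q>\frac12$. Both kinds lie in Harish-Chandra's Schwartz space. The transform $\hat f(\nu)=\int f\,\Phi^p_{\rho+\imath\nu}\,d\mbox{vol}_p$ is a Schwartz function on $\RR^p$, and
$$
f\;=\;C\int_{\RR^p}d\nu\;|{\bf c}_p(\imath\nu)|^{-2}\;\hat f(\nu)\;\Phi^p_{\rho-\imath\nu}\;,
$$
with $C$ independent of $f$.

\vspace{.2cm}

The formula in (S3) shows that $|{\bf c}_p(\imath\nu)|^{-2}$ equals $\prod_{\alpha>0}(\alpha\cdot\nu)^2$ times a positive, continuous and polynomially bounded function.

\subsection{Removal of closed channels}

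Let $k\leq p$ and write $\tau'=(\tau_1,\ldots,\tau_k)$ and $\tau^{s/2}=\prod_j\tau_j^{s_j/2}$. Introduce
$$
\sigma\;=\;(\rho_1,\ldots,\rho_k)\;,\qquad
\Dd_k\;=\;\bigl\{s\in\CC^k\;\big|\;|\rho_j-\RE s_j|<\rho_{k+1}\mbox{ for }j=1,\ldots,k\bigr\}\;.
$$

\begin{lemma}
\label{lem-boundary}
Let $W\in\overline{\UM}_p$ with $\tau_k>0$. Then $\Delta_k(\kappa\cdot W)>0$ for almost all $\kappa$. For $s\in\Dd_k$ the integral $\Phi^p_s$ converges absolutely, is holomorphic in $s$ and is continuous on $\{\tau_k>0\}$. For real $s\in\Dd_k$, uniformly on this set,
\begin{equation}
\label{eq-compare}
\Phi^p_s(\tau)\;\asymp\;\Phi^k_s(\tau')\;\geq\;c\;\tau^{s/2}\;.
\end{equation}
\end{lemma}

\noindent {\bf Proof.} Let $s$ be real and suppose first that $\tau_p>0$. Ordering the $|\lambda_j|$ increasingly does not move the entries $\rho_{k+1},\ldots,\rho_p$. A root involving one of these entries is not orthogonal to the ordered vector. Hence (S1) and (S2) give the same expression for $\Phi^p_s$ and $\Phi^k_s$. Passing to the ordered vector can only increase $\lambda\cdot x$, which gives the lower bound.

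Now approximate a singular $D$ by invertible ones. By Fatou's lemma the upper bound in \eqref{eq-compare} persists. For $s=(-\frac12,\ldots,-\frac12)$ one has $\Delta^s=\Delta_k^{-1/4}$, so that $\Delta_k>0$ almost everywhere. For general $s$, the upper bound at $(1+\epsilon)\RE s\in\Dd_k$ shows that the integrands are bounded in $L^{1+\epsilon}(K_p)$, locally uniformly on $\{\tau_k>0\}$. This implies continuity, hence also the lower bounds. Holomorphy follows by dominated convergence.
\hfill $\Box$

\begin{lemma}
\label{lem-exact}
For $\nu\in\RR^k$ one has $\Phi^p_{\sigma-\imath\nu}(\tau',0,\ldots,0)=\omega(\nu)\,\Phi^k_{\sigma-\imath\nu}(\tau')$ with
$$
\omega(\nu)\;=\;C\;\prod_{j=1}^k\left|\frac{\Gamma(\frac{\rho_{k+1}+\imath\nu_j}2)}{\Gamma(\frac{\rho_{p+1}+\imath\nu_j}2)}\right|^2\;.
$$
In particular, $1/\omega$ is positive, continuous and polynomially bounded.
\end{lemma}

\noindent {\bf Proof.} Let $s\in\Dd_k$ and $W'\in\UM_k$. In the integral $\Phi^p_s(W'\oplus\nul)$ replace $\kappa$ by $\kappa\kappa'$ and average over $\kappa'\in K_k$. Almost every $\kappa$ is of the form $b\bar n$. Write the matrix $\bar n'$ of \eqref{eq-blocks} as $b''\kappa''\in B_kK_k$. Then \eqref{eq-equiv} gives
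$$
\int_{K_k}d\kappa'\;\Delta^s\bigl(\kappa\kappa'\cdot(W'\oplus\nul)\bigr)\;=\;\chi_s(b)\,\chi_s(b'')\;\Phi^k_s(W')\;.
$$
Hence $\Phi^p_s(\tau',0,\ldots,0)$ is a multiple of $\Phi^k_s(\tau')$. The factor is $\Phi^p_s(1,\ldots,1,0,\ldots,0)$, so it is holomorphic on $\Dd_k$.

To identify it, take $0<\lambda_1<\ldots<\lambda_k<\rho_{k+1}$. Send first $x_{k+1},\ldots,x_p$ and then $x_1,\ldots,x_k$ to infinity, with diverging differences. By continuity and (S3), the factor is ${\bf c}_p(\lambda_1,\ldots,\lambda_k,\rho_{k+1},\ldots,\rho_p)/{\bf c}_k(\lambda_1,\ldots,\lambda_k)$. As $\rho_l+\beta=\rho_{l+1}$, this telescopes to
$$
C\;\prod_{j=1}^k\;\prod_\pm\;\frac{\Gamma(\frac{\rho_{k+1}\pm\lambda_j}2)}{\Gamma(\frac{\rho_{p+1}\pm\lambda_j}2)}\;.
$$
Analytic continuation to $\lambda=\imath\nu$ and Stirling's formula finish the proof.
\hfill $\Box$

\begin{lemma}
\label{lem-error}
Let $p>k$. There is $y\in\RR^{k+1}$ with $y_{k+1}>0$ such that, for $u\in(0,\frac12)$, $\nu\in\RR^k$ and $\tau_k>0$,
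$$
\bigl|\,\Phi^p_{\sigma-\imath\nu}(\tau)-\omega(\nu)\,\Phi^k_{\sigma-\imath\nu}(\tau')\,\bigr|
\;\leq\;C_u\,(1+|\nu|)\;\tau^{(\sigma+uy)/2}\;.
$$
\end{lemma}

\noindent {\bf Proof.} Let $D'$ be obtained from $D$ by setting the last $p-k$ entries to zero, so that $\|D-D'\|\leq\tau_{k+1}$. By Lemma~\ref{lem-exact} we have to compare the averages of $\Delta^{\sigma-\imath\nu}$ at $W=\kappa\cdot\imath D$ and at $W'=\kappa\cdot\imath D'$. One has $\IM W=R^*DR$ with $R=(\kappa_1-\imath\kappa_2D)^{-1}$, and likewise with primes.

We first bound $R$. If $\kappa$ is multiplied from the left by $\sm{\cos\theta}{\sin\theta}{-\sin\theta}{\cos\theta}\in K_p$, then $R^{-1}$ becomes
$$
\tfrac12\,e^{-\imath\theta}\,(\kappa_1-\imath\kappa_2)(\one+D)\;+\;\tfrac12\,e^{\imath\theta}\,(\kappa_1+\imath\kappa_2)(\one-D)\;.
$$
The modulus of its determinant is at least $2^{-p}\prod_{j=1}^p|1-z_je^{2\imath\theta}|$ with $z_j\in\CC$ independent of $\theta$. The integral of $|1-ze^{2\imath\theta}|^{-1/2}$ over $\theta$ is bounded uniformly in $z\in\CC$. H\"older's inequality and Cramer's rule thus give $\int d\kappa\,\|R\|^{1/(2p)}\leq C$ for all $\nul\leq D\leq\one$.

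Next set $\Theta=\|[\IM W']_k^{-1}\|\,\|\IM W-\IM W'\|$. As $\|R-R'\|\leq\tau_{k+1}\|R\|\,\|R'\|$,
$$
\Theta\;\leq\;\tau_{k+1}\;\bigl(1+\|R\|+\|R'\|\bigr)^{2k+1}\;\Delta_k(W')^{-1}\;.
$$
For small $\delta>0$, Lemma~\ref{lem-boundary} and (S2) at $s=(-4\delta,\ldots,-4\delta)$ give $\int d\kappa\,\Delta_k(W')^{-2\delta}\leq C\tau_k^{-2k\delta}$. By the Cauchy-Schwarz inequality there is hence $\delta\in(0,1)$ with
\begin{equation}
\label{eq-Theta}
\int d\kappa\;\Theta^\delta\;\leq\;C\,\bigl(\tau_{k+1}\,\tau_k^{-k}\bigr)^\delta\;.
\end{equation}

If $\Theta\leq\frac12$, then $|\log\Delta_j(W)-\log\Delta_j(W')|\leq C\Theta$ for $j\leq k$. For all values of $\Theta$ it follows that
$$
\bigl|\Delta^{\sigma-\imath\nu}(W)-\Delta^{\sigma-\imath\nu}(W')\bigr|
\;\leq\;C\,(1+|\nu|)\,\min(\Theta,1)\,\bigl(\Delta^\sigma(W)+\Delta^\sigma(W')\bigr)\;.
$$
Integrate and apply H\"older's inequality with exponents $\frac1u$ and $\frac1{1-u}$. The first factor is bounded by the $u$th power of \eqref{eq-Theta}. The second involves $\Phi^p_s$ at $s=\frac{\sigma}{1-u}\in\Dd_k$, for which $\lambda_j=-\frac{u}{1-u}\rho_j$ if $j\leq k$. By \eqref{eq-compare}, (S1) and (S2), one has $(\Phi^p_s)^{1-u}\leq C_u\,\tau^{(1-2u)\sigma/2}$, both for $D$ and for $D'$. The lemma follows with $y=-2\sigma+2\delta(e_{k+1}-k\,e_k)$.
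\hfill $\Box$

\section{Transfer matrices of the wire}
\label{sec-transfer}

From now on $G,K,B,\Nn$ stand for $G_L,K_L,B_L,\Nn_L$, and $p=p_-$. The transfer matrices and their products are
$$
\Tt(V)\;=\;\begin{pmatrix}\nul&\one\\-\one&A+V-E\end{pmatrix}\;\in\;G\;,
\qquad
M_N\;=\;\Tt(V_1)\cdots\Tt(V_N)\;.
$$

\subsection{Transmission eigenvalues}

\begin{proposi}
\label{prop-landauer}
There is $h_-\in G$, depending only on $Z_-$, such that almost surely
$$
(\tau_1,\ldots,\tau_p)\;=\;\tau\bigl([h_-M_N\cdot Z_+]_p\bigr)\;.
$$
Moreover, $\tau_j=0$ for $j>\min(p_-,p_+)$.
\end{proposi}

\noindent {\bf Proof.} The last claim is clear from \eqref{eq-t}. All resolvents below exist almost surely, because the relevant determinants are non-zero polynomials in the potential. Write $\IM Z_-=\gamma\gamma^*$ with an $L\times p$ matrix $\gamma$ of rank $p$, real if $\beta=1$. Let $\Gg^0$ be defined as $\Gg$ with $Z_-$ replaced by $\RE Z_-=\frac12(Z_-+Z_-^*)$, and set $W=\gamma^*\Gg^0_{1,1}\gamma$. The resolvent identity gives
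$$
\Gg_{N,1}\,\gamma\;=\;\Gg^0_{N,1}\,\gamma\,(\one-\imath W)^{-1}\;,
\qquad
\IM W\;=\;(\Gg^0_{N,1}\gamma)^*\,(\IM Z_+)\,\Gg^0_{N,1}\gamma\;.
$$
The non-zero eigenvalues of $t^*t$ are those of $4(\Gg_{N,1}\gamma)^*(\IM Z_+)\Gg_{N,1}\gamma$, and this is the matrix \eqref{eq-tau}. Eliminating the slices one by one from the right with the Schur complement formula shows
$$
\Gg^0_{1,1}\;=\;\sm{\one}{\nul}{-\RE Z_-}{\one}\,M_N\cdot Z_+\;.
$$
Finally complete $\gamma$ to an invertible $L\times L$ matrix $\tilde\gamma$, real if $\beta=1$. The map $Z\mapsto\tilde\gamma^*Z\tilde\gamma$ is the action of an element of $G$, and $W=[\tilde\gamma^*\Gg^0_{1,1}\tilde\gamma]_p$.
\hfill $\Box$

\subsection{Regularity of products}

For real strips, absolute continuity of long products goes back to Lacroix (see \cite{CL}), and the Lie algebra calculation below to Goldsheid and Margulis \cite{GM}. We need a quantitative version for both symmetry classes.

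\begin{proposi}
\label{prop-density}
There is $n_0$ such that for $n\geq n_0$ the law of $M_n$ has a continuous density $f_n$ with respect to the Haar measure of $G$, and $\|h\|^mf_n(h)$ is bounded for every $m$.
\end{proposi}

\noindent {\bf Proof.} Consider $M_n$ as a polynomial map from $\RR^{nL}$ to $G$. We first show that its differential is somewhere surjective for large $n$. The real Zariski closure $\Zz_n$ of its image is irreducible, and its dimension is the maximal rank of the differential. One has $\Zz_nM\subset\Zz_{n+m}$ for every value $M$ of $M_m$. So the dimensions increase and eventually stabilize, and from then on $\Zz_nM=\Zz_{n+m}$. The closed group $\{h\in G\,|\,\Zz_nh=\Zz_n\}$ then contains all quotients $MM'^{-1}$ of two values of $M_m$. Among these are
$$
\Tt(\nul)^j\,\sm{\one}{\nul}{V}{\one}\,\Tt(\nul)^{-j}\;,\qquad j=0,1,2\;,
$$
for all real diagonal $V$. Conjugate this group by $\Tt(\nul)^{-1}$ and call the resulting Lie algebra $\mathfrak h$. With $A'=A-E$, it contains
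$$
\begin{pmatrix}\nul&V\\\nul&\nul\end{pmatrix}\;,\qquad
\begin{pmatrix}\nul&\nul\\V&\nul\end{pmatrix}\;,\qquad
\begin{pmatrix}VA'&-V\\A'VA'&-A'V\end{pmatrix}\;.
$$

Set $d(Y)=\diag(Y,-Y^*)$. Commutators of the first two matrices give all $d(V)$. Hence $\mathfrak h$ contains the weight components, with respect to the $d(V)$, of each of its elements. Applied to the third matrix this yields $d(A_{jl}|j\rangle\langle l|)\in\mathfrak h$ for $j\neq l$. Iterated commutators give $d(z|j\rangle\langle l|)\in\mathfrak h$ whenever $z$ is the product of the entries of $A$ along a self-avoiding path from $j$ to $l$. For $\beta=1$, connectedness gives all real $z$ for all $j\neq l$. For $\beta=2$, a cycle with non-real product provides two such paths for one pair $(j,l)$, and their products span $\CC$ over $\RR$. Further commutators change one index at a time and, as $L\geq3$, give all complex $z$ for all pairs. Commuting with the first two matrices at $V=\one$, one obtains $\sm{\nul}{Y}{\nul}{\nul}$ and $\sm{\nul}{\nul}{Y}{\nul}$ for all selfadjoint $Y$ (real if $\beta=1$). These generate the Lie algebra of $G$. Thus $\Zz_n=G$.

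Fix such an $n$. Let $J$ be a minor of size $\dim G$ of $M_n^{-1}dM_n$ that is a non-zero polynomial. Then $\PP(|J|<\delta)\leq C\delta^{\,\epsilon}$ for some $\epsilon>0$. Indeed, in one variable this follows by factorization and boundedness of the density, and in general by induction applied to the leading coefficient. On $\{|J|\geq\delta\}$ apply the change of variables formula to the $\dim G$ variables selected by $J$, keeping the others fixed. The number of non-degenerate preimages is bounded by B\'ezout's theorem. For a Borel set $Y\subset G$ of Haar measure $|Y|$ this gives
$$
\PP(M_n\in Y)\;\leq\;C\,\delta^{\,\epsilon}+C\,|Y|/\delta\;.
$$
Optimizing $\delta$ yields $\PP(M_n\in Y)\leq C|Y|^{\epsilon/(1+\epsilon)}$. So there is a density $f_n$, and the choice $Y=\{f_n>a\}$ shows $|Y|\leq Ca^{-1-\epsilon}$. Hence $f_n\in L^q$ for $1\leq q<1+\epsilon$.

All moments of $\|M_n\|$ are finite. By H\"older's inequality $\|h\|^mf_n(h)$ thus lies in the same spaces for every $m$. Choose $j$ with $\frac{j}{j-1}<1+\epsilon$. Young's inequality on the unimodular group $G$ and submultiplicativity of the norm show that the $j$-fold convolution $f_{jn}$ has the stated properties. They are preserved under convolution with the law of $\Tt(V_1)$, by dominated convergence.
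\hfill $\Box$

\subsection{Elliptic channels}

For $n\geq n_0$ let $\Ss_n=\{f_n>0\}$. These sets are open, they satisfy $\Ss_n\Ss_m\subset\Ss_{n+m}$, and $\Ss_n$ is dense in the support of the law of $M_n$. The hypothesis on $E$ is used only in the next proposition. Its proof relies on Krein's observation that eigenvalues of definite type cannot leave the unit circle \cite{YS}.

\begin{proposi}
\label{prop-elliptic}
If $E$ admits $k$ elliptic channels, then some $\Ss_m$ contains a matrix $h_*=h_0^{-1}a_xh_0$ with $h_0\in G$ and $0=x_1=\ldots=x_k<x_{k+1}<\ldots<x_L$.
\end{proposi}

\noindent {\bf Proof.} Take $V$ as in the hypothesis. Diagonalizing $A+V-E$ splits $\Tt(V)$ into blocks $\sm{0}{1}{-1}{\mu_j}$. At least $k$ of them have $\mu_j=2\cos\eta_j$ with $0<\eta_j<\pi$, and the others have real eigenvalues. The Hermitian form $(\phi,\psi)\mapsto\IM(\psi^*\phi)$ on $\CC^L\oplus\CC^L$ is preserved by $G$. On the eigenvector $(1,e^{\pm\imath\eta_j})$ for the eigenvalue $e^{\pm\imath\eta_j}$ it takes the value $\mp\sin\eta_j$.

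Since $0<\eta_j+\eta_l<2\pi$, every large prime $n$ satisfies $n(\eta_j+\eta_l)\notin2\pi\ZZ$ for all $j,l$. The eigenvalue groups $\{e^{\imath n\eta_j}\}$ and $\{e^{-\imath n\eta_j}\}$ of $\Tt(V)^n$ are then disjoint from each other and from the remaining spectrum. The form is definite on both spectral subspaces. It remains so on the corresponding spectral subspaces of all nearby $h\in G$, which therefore have at least $2k$ eigenvalues on the unit circle.

Choose such an $h$ in $\Ss_n$ with simple spectrum. Let $h=h'h''$ be its Jordan decomposition into commuting elliptic and hyperbolic elements of $G$. The closure of the group generated by $h'$ is a compact abelian Lie group commuting with $h''$, and its elements of finite order are dense. As $\Ss_n$ is open, we may assume that $h'$ has finite order. Then a power of $h''$ lies in some $\Ss_m$. It is conjugate to some $a_x$ and has the eigenvalue $1$ at least $2k$ times, so that $x_1=\ldots=x_k=0$. A small change of the other $x_j$ makes the inequalities strict.
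\hfill $\Box$

\section{Asymptotics for long wires}
\label{sec-asym}

In this section $E$ admits $k$ elliptic channels, and $\sigma=(\rho_1,\ldots,\rho_k,0,\ldots,0)$.

\subsection{Transfer operators}

Let $X=B\backslash G=(B\cap K)\backslash K$ be the flag manifold, with the right action of $G$ and the probability measure induced by $d\kappa$. Given $s\in\CC^L$, a function $F$ on $X$ is extended from $K$ to $G$ by $F(b\kappa)=\chi_s(b)F(\kappa)$. Set
$$
(P_sF)(h)\;=\;\EE\;F\bigl(h\,\Tt(V_1)\bigr)\;.
$$
If $\kappa h=b\kappa'$, then $\|h\|^{-1}\leq|b_{jj}|\leq\|h\|$. Hence $P_s$ is a bounded operator on $C(X)$ and is entire in $s$. For $n\geq n_0$, the Iwasawa decomposition of the Haar measure shows that $P_s^n$ has the integral kernel
\begin{equation}
\label{eq-kernel}
P^n_s(\kappa,\kappa')\;=\;\int_Bdb\;f_n(\kappa^{-1}b\,\kappa')\,\chi_s(b)\;=\;\int_{\RR^L}dz\;e^{s\cdot z}\;w_n(\kappa,\kappa',z)\;.
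\end{equation}
Here $db$ is a left Haar measure and $z_j=\log|b_{jj}|$. By Proposition~\ref{prop-density}, $w_n\geq0$ is continuous and decays faster than any exponential in $z$, uniformly in $\kappa,\kappa'$. So the kernel is continuous, and $P^n_s$ is compact on $C(X)$ and bounded from $L^1(X)$ to $C(X)$. For real $s$, the kernel is positive at $(\xi,\xi')\in X\times X$ exactly if $\xi'\in\xi\Ss_n$.

For $W\in\overline{\UM}_L$ let $F_{s,W}(h)=\Delta^s(h\cdot W)$ where this is defined. By \eqref{eq-equiv} it obeys the extension rule above, and
\begin{equation}
\label{eq-cone}
\int_XF_{s,W}\;=\;\Phi^L_s(W)\;,\qquad\qquad P_s^N1\;=\;\EE\;F_{s,M_N\cdot\imath\one}\;.
\end{equation}
For real $s$ let $e^{\Lambda(s)}$ be the spectral radius of $P_s$. It is positive because $\inf P_s1>0$. One has $\int P_s^N1\leq\|P_s^N\|\leq C\int P_s^{N-n_0}1$, and therefore
\begin{equation}
\label{eq-Lambda}
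\Lambda(s)\;=\;\lim_{N\to\infty}\;\frac1N\;\log\,\EE\;\Phi^L_s(M_N\cdot\imath\one)\;.
\end{equation}
Thus $\Lambda(0)=0$, the function $\Lambda$ is convex by H\"older's inequality, and it has the symmetries (S1). The rate in Theorem~\ref{theo-k} is
$$
r_k\;=\;e^{\Lambda(\sigma)}\;,
$$
which does not involve the leads.

\subsection{A Harnack inequality}

The first part of the next lemma is in the spirit of the theory of control sets on flag manifolds \cite{ST}.

\begin{lemma}
\label{lem-harnack}
There are $n_1\geq n_0$, $c>0$ and a non-empty open set $\Omega\subset X$ such that

\noindent {\rm (i)} $P^{n_1}_\sigma(\xi,\xi')\geq c$ for all $\xi\in X$ and $\xi'\in\Omega$,

\noindent {\rm (ii)} $\inf_XP^{n_1}_\sigma F_{\sigma,W}\geq c\int_XF_{\sigma,W}$ for all $W\in\UM_L$.
\end{lemma}

\noindent {\bf Proof.} (i) Let $h_*=h_0^{-1}a_xh_0\in\Ss_m$ be as in Proposition~\ref{prop-elliptic}, and $\Ss=\bigcup_{j\geq1}\Ss_{jm}$. Let $X_0\subset X$ be the image of $BG_kh_0$. Writing $h_0=b_0\kappa_0$, it is also the image of $K_k\kappa_0$, so it is compact and connected. As $a_x\in B$ commutes with $G_k$, every point of $X_0$ is fixed by $h_*$.

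We claim that $X_0\subset\xi\Ss$ for every $\xi\in X$. The set $\xi\Ss$ is open, so it contains a point $B\bar nh_0$ with $\bar n\in\Nn$. It then contains all the points $B\bar nh_0h_*^j=B\,a_x^{-j}\bar n\,a_x^j\,h_0$. By \eqref{eq-contract} these converge to a point of $X_0$. Now let $\zeta\in X_0$ be any point in the closure of $\xi\Ss$. Then $\zeta=\xi'h$ with $\xi'\in\xi\Ss$ and $h$ so close to the identity that $hh_*\in\Ss_m$. Hence $\zeta=\zeta h_*=\xi'hh_*\in\xi\Ss$. Therefore $X_0\cap\xi\Ss$ is non-empty, open and closed in $X_0$, which proves the claim.

The sets $\{(\xi,\zeta)\in X\times X_0\,|\,\zeta\in\xi\Ss_{jm}\}$ are thus an open cover of the compact space $X\times X_0$. They increase with $j$ because $h_*$ fixes $\zeta$. So for one $n_1=jm$ the kernel is positive on $X\times X_0$. By continuity it is bounded below on $X\times\Omega$ for a neighborhood $\Omega$ of $X_0$.

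(ii) By (i) it suffices to show $\int_\Omega F_{\sigma,W}\geq c\,\Phi^L_\sigma(W)$. There is an open neighborhood $O\subset K$ of $\kappa_0$ such that the image of $K_kO$ lies in $\Omega$. By the first identity in \eqref{eq-blocks},
\begin{equation}
\label{eq-fibre}
\int_\Omega F_{\sigma,W}\;\geq\;\int_{K_k}d\kappa'\int_Od\kappa\;\Delta^\sigma(\kappa'\kappa\cdot W)\;=\;\int_Od\kappa\;\Xi_k\bigl([\kappa\cdot W]_k\bigr)\;.
\end{equation}
Fix a compact subset of $K\cap B\Nn$ of measure larger than $1-\frac12|O|$. Write $W=\tilde\kappa\,a_x\cdot\imath\one$, where $x$ now denotes the coordinates of $W$. For $\kappa$ in a subset of $O$ of measure at least $\frac12|O|$, one has $\kappa\tilde\kappa=b\bar n$ with $b$ and $\bar n$ in compact sets independent of $W$. By \eqref{eq-contract}, the point $W'=a_x^{-1}\bar n\,a_x\cdot\imath\one$ then lies in a fixed compact subset of $\UM_L$. Moreover, \eqref{eq-blocks} gives
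$$
[\kappa\cdot W]_k\;=\;[b\,a_x\cdot W']_k\;=\;b'\,a_{(x_1,\ldots,x_k)}\,h'\cdot\imath\one
$$
with $b',h'$ in a fixed compact subset of $G_k$. Comparing singular values shows that the coordinates of $[\kappa\cdot W]_k$ differ from $(x_1,\ldots,x_k)$ by a bounded amount. By (S2), the right side of \eqref{eq-fibre} is at least $c\,\Xi_k(\tau_1(W),\ldots,\tau_k(W))$. By \eqref{eq-compare} this is at least $c\,\Phi^L_\sigma(W)$.
\hfill $\Box$

\subsection{The leading eigenvalue}

\begin{proposi}
\label{prop-gap}
{\rm (i)} $\Lambda$ extends holomorphically to a complex neighborhood of $\sigma$. Uniformly on it, $P_s^N=e^{N\Lambda(s)}(\Pi_s+\Oo(e^{-cN}))$ with a holomorphic family of rank one projections $\Pi_s$. The projection $\Pi_\sigma$ preserves strict positivity.

\noindent {\rm (ii)} For $\nu\in\RR^L$ one has $\|P^N_{\sigma+\imath\nu}\|\leq C\,r_k^N\,e^{-cN\min(|\nu|^2,1)}$.

\noindent {\rm (iii)} The Hessian $\Lambda''(\sigma)$ is positive definite, $\partial_j\Lambda(\sigma)=0$ for $j\leq k$, and $r_k<1$.

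\noindent {\rm (iv)} If $k<L$, then $\partial_{k+1}\Lambda(\sigma)<0$ and $\Lambda(\sigma+\rho_{k+1}e_{k+1})<\Lambda(\sigma)$.
\end{proposi}

\noindent {\bf Proof.} (i) The operator $P_\sigma$ is positive and has a compact power. So $r_k$ is a pole of its resolvent, say of order $m$. The leading Laurent coefficient is a non-zero positive operator. Hence
$$
\psi\;=\;\lim_{z\downarrow r_k}\;(z-r_k)^m\sum_{N\geq0}z^{-N-1}P_\sigma^N1
$$
is a non-negative eigenfunction for $r_k$ which does not vanish identically. By \eqref{eq-cone}, the inequality of Lemma~\ref{lem-harnack}(ii) holds for every $P^N_\sigma1$, hence for $\psi$. Thus $r_k^{n_1}\inf\psi\geq c\int\psi>0$.

Now $Q=r_k^{-1}\psi^{-1}P_\sigma\psi$ is a Markov operator, and it satisfies Doeblin's condition by Lemma~\ref{lem-harnack}(i). So $Q^N$ converges exponentially fast in norm to the integral against a probability measure. This is (i) at $s=\sigma$. Analytic perturbation theory of an isolated simple eigenvalue \cite{Kat} extends it to a neighborhood.

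(ii) On $X\times\Omega$, the quotient of the kernels of $P^{n_1}_{\sigma+\imath\nu}$ and $P^{n_1}_\sigma$ is by \eqref{eq-kernel} the characteristic function of a probability density on $\RR^L$. These densities are uniformly bounded, and each has half of its mass in a fixed ball. The part of this ball where $1-\cos(\nu\cdot z-\theta)<\epsilon\min(|\nu|^2,1)$ has volume $\Oo(\sqrt\epsilon)$, uniformly in $\nu$ and $\theta$. Hence the modulus of the quotient is at most $1-c\min(|\nu|^2,1)$. Elsewhere the first kernel is still dominated by the second. With $Q_\nu=r_k^{-1}\psi^{-1}P_{\sigma+\imath\nu}\psi$ this gives $\|Q_\nu^{n_1}\|\leq1-c\min(|\nu|^2,1)$. Since $\|Q_\nu\|\leq1$, item (ii) follows.

(iii) By (i) and (ii), $\RE\Lambda(\sigma+\imath\nu)\leq\Lambda(\sigma)-c|\nu|^2$ for small $\nu$. So the Hessian is positive definite. At $\sigma$ one has $\lambda_1=\ldots=\lambda_k=0$, and $\Lambda$ is even in each of these variables. This gives $\partial_j\Lambda(\sigma)=0$. On the segment from $\sigma$ to $0$, the convex function $\Lambda$ thus starts with zero slope and positive curvature. Hence $\Lambda(\sigma)<\Lambda(0)=0$.

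(iv) The convex function $u\mapsto\Lambda(\sigma+ue_{k+1})$ is strictly convex near $0$. By the sign change of $\lambda_{k+1}$ it takes equal values at $0$ and $2\rho_{k+1}$. Both claims follow.
\hfill $\Box$

\subsection{The limit law}

Let $j\leq\min(p_-,p_+)$, $s\in\Dd_j$ and $N\geq n_0$. As $\tau_j(Z_+)>0$, Lemma~\ref{lem-boundary} shows that $\Delta_j(h\cdot Z_+)>0$ for almost every $h\in G$ and that $F_{s,Z_+}\in L^1(X)$. By Propositions~\ref{prop-landauer} and \ref{prop-density}, the transmission eigenvalue $\tau_j$ is therefore almost surely positive. Proposition~\ref{prop-landauer} and \eqref{eq-blocks} now give the exact formula
\begin{equation}
\label{eq-exactmean}
\EE\;\Phi^p_s(\tau_1,\ldots,\tau_p)\;=\;\ell_s\bigl(P_s^{N-n_0}\varphi_s\bigr)\;,
\end{equation}
where
$$
\varphi_s\;=\;P_s^{n_0}F_{s,Z_+}\;\in\;C(X)\;,\qquad\qquad\ell_s(F)\;=\;\int_{K_p}d\kappa\;F(\kappa h_-)\;.
$$
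For fixed $\RE s$, both $\varphi_s$ and the functional $\ell_s$ on $C(X)$ are bounded and continuous in $\IM s$. For real $s$, the function $\varphi_s$ is strictly positive and $\ell_s$ is a non-zero positive functional.

The next lemma says that a further open channel is exponentially costly. We set $\tau_{L+1}=0$.

\begin{lemma}
\label{lem-next}
Let $k\leq\min(p_-,p_+)$ and $y\in\RR^{k+1}$ with $y_{k+1}>0$. For every sufficiently small $u>0$ there are $c,C>0$ such that $\EE\,\tau^{(\sigma+uy)/2}\leq C\,e^{-cN}r_k^N$.
\end{lemma}

\noindent {\bf Proof.} If $k=\min(p_-,p_+)$, the left side vanishes. Otherwise $s=\sigma+uy$ lies in $\Dd_{k+1}$ for small $u$. Then \eqref{eq-compare} with $k+1$ in place of $k$, formula \eqref{eq-exactmean} and Proposition~\ref{prop-gap}(i) give $\EE\,\tau^{s/2}\leq Ce^{N\Lambda(s)}$. By Proposition~\ref{prop-gap}(iii) and (iv),
$$
\Lambda(s)\;=\;\Lambda(\sigma)+u\,y_{k+1}\,\partial_{k+1}\Lambda(\sigma)+\Oo(u^2)\;<\;\Lambda(\sigma)
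$$
for small $u$.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-k}. The statements on the rates are contained in Proposition~\ref{prop-gap}, applied to $1,\ldots,k$. For $\nu\in\RR^k$ set $I_N(\nu)=r_k^{-N}\,\EE\,\Phi^p_{\sigma-\imath\nu}(\tau)$. By \eqref{eq-exactmean} and Proposition~\ref{prop-gap},
\begin{equation}
\label{eq-gauss}
|I_N(\nu)|\;\leq\;C\,e^{-cN\min(|\nu|^2,1)}\;,
\qquad
\lim_{N\to\infty}I_N\Bigl(\frac\nu{\sqrt N}\Bigr)\;=\;C_0\;e^{-\frac12\nu\cdot\Lambda''(\sigma)\nu}\;,
\end{equation}
with $C_0=r_k^{-n_0}\ell_\sigma(\Pi_\sigma\varphi_\sigma)>0$. Lemmas~\ref{lem-error} and \ref{lem-next}, used with one small value of $u$, give
$$
r_k^{-N}\;\EE\;\Phi^k_{\sigma-\imath\nu}(\tau_1,\ldots,\tau_k)\;=\;\frac{I_N(\nu)+\Oo\bigl((1+|\nu|)\,e^{-cN}\bigr)}{\omega(\nu)}\;.
$$
For $p=k$ this holds trivially with $\omega=1$.

Let $f$ be a test function and take the expectation of the inversion formula (S4) on $\UM_k$. Since $\hat f$ is a Schwartz function while $1/\omega$ and $|{\bf c}_k|^{-2}$ are polynomially bounded,
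$$
r_k^{-N}\;\EE\,f(\tau_1,\ldots,\tau_k)\;=\;C\int_{|\nu|\leq1}d\nu\;\frac{\hat f(\nu)\,I_N(\nu)}{\omega(\nu)\,|{\bf c}_k(\imath\nu)|^{2}}\;+\;\Oo(e^{-cN})\;.
$$
Replace $\nu$ by $\nu/\sqrt N$ and recall that there are $k^2$ positive roots. Dominated convergence and \eqref{eq-gauss} yield
$$
\lim_{N\to\infty}N^{k^2+\frac k2}\,r_k^{-N}\,\EE\,f(\tau_1,\ldots,\tau_k)
\;=\;C'\,\hat f(0)\int_{\RR^k}d\nu\;e^{-\frac12\nu\cdot\Lambda''(\sigma)\nu}\prod_{\alpha>0}(\alpha\cdot\nu)^2\;,
$$
where $C'>0$ does not depend on $f$. As $\hat f(0)=\int f\,dm_k$, this proves \eqref{eq-main} for all test functions. By approximation from above and below it extends to continuous $f$ of compact support, and to indicator functions of relatively compact sets with $m_k$-null boundary.

For \eqref{eq-tail}, let $\epsilon>0$ be so small that $a-L\epsilon>k-1$. Then
$$
\{\tau_1+\ldots+\tau_k>a\}\;\subset\;\{g>a\}\;\subset\;\{\tau_1+\ldots+\tau_k>a-L\epsilon\}\,\cup\,\{\tau_{k+1}>\epsilon\}\;.
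$$
On the two sets involving the sum, $\tau_k$ is bounded away from $0$, so \eqref{eq-main} applies to them. Lemma~\ref{lem-next} with $y=e_{k+1}$ and Markov's inequality give
\begin{equation}
\label{eq-nextopen}
\PP(\tau_{k+1}>\epsilon)\;\leq\;C_\epsilon\,e^{-cN}\,r_k^N\;.
\end{equation}
Letting $N\to\infty$ and then $\epsilon\to0$ completes the proof.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-one}. Take $k=1$. For $q>\frac12$ the power $\tau^q$ is a test function, so \eqref{eq-main} has been proven for it. By \eqref{eq-Xi1}, termwise integration and Gauss' summation formula,
$$
\int\tau^q\,dm_1\;=\;\int_0^1d\tau\;\tau^{q-\frac32}\;{}_2F_1\bigl(\tfrac12,\tfrac12;1;1-\tau\bigr)
\;=\;\frac{{}_2F_1(\frac12,\frac12;q+\frac12;1)}{q-\frac12}
\;=\;\frac{\Gamma(q-\frac12)^2}{\Gamma(q)^2}\;.
$$
For $0<u\leq\min(2q-1,2)$, both $\Tr((t^*t)^q)-\tau_1^q$ and $g^q-\tau_1^q$ lie between $0$ and $C\,\tau_1^{1/2}\tau_2^{u/2}$. By Lemma~\ref{lem-next} their expectations are $\Oo(e^{-cN}r_1^N)$. Hence
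$$
\EE\,\Tr\bigl((t^*t)^q\bigr)\;\sim\;\EE\,g^q\;\sim\;C_1\;\frac{\Gamma(q-\frac12)^2}{\Gamma(q)^2}\;N^{-\frac32}\,r_1^N\;.
$$
The quotient of Gamma functions equals $\pi$ for $q=1$ and $\frac\pi4$ for $q=2$. This proves (i), (ii) and (iii). Item (iv) follows from \eqref{eq-main} for the indicator function of $(a,1]$, together with \eqref{eq-nextopen}.
\hfill $\Box$

\begin{thebibliography}{MWGG}

\bibitem[Abr]{Abr} A.~A.~Abrikosov, {\sl The paradox with the static conductivity of a one-dimensional metal}, Solid State Commun. {\bf 37}, 997--1000 (1981).

\bibitem[BD]{BD} S.~Bachmann, W.~De~Roeck, {\sl From the Anderson model on a strip to the DMPK equation and random matrix theory}, J. Stat. Phys. {\bf 139}, 541--564 (2010).

\bibitem[Bee]{Bee} C.~W.~J.~Beenakker, {\sl Random-matrix theory of quantum transport}, Rev. Mod. Phys. {\bf 69}, 731--808 (1997).

\bibitem[Bou]{Bou} P.~Bougerol, {\sl Th\'eor\`eme central limite local sur certains groupes de Lie}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14}, 403--432 (1981).

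\bibitem[CL]{CL} R.~Carmona, J.~Lacroix, {\sl Spectral theory of random Schr\"odinger operators} (Birkh\"auser, Boston, 1990).

\bibitem[Fra]{Fra} K.~Frahm, {\sl Equivalence of the Fokker-Planck approach and the nonlinear $\sigma$ model for disordered wires in the unitary symmetry class}, Phys. Rev. Lett. {\bf 74}, 4706--4709 (1995).

\bibitem[GV]{GV} R.~Gangolli, V.~S.~Varadarajan, {\sl Harmonic analysis of spherical functions on real reductive groups} (Springer, Berlin, 1988).

\bibitem[GM]{GM} I.~Ya.~Goldsheid, G.~A.~Margulis, {\sl Lyapunov indices of a product of random matrices}, Russian Math. Surveys {\bf 44}:5, 11--71 (1989).

\bibitem[Hel]{Hel} S.~Helgason, {\sl Groups and geometric analysis} (Academic Press, Orlando, 1984).

\bibitem[Kat]{Kat} T.~Kato, {\sl Perturbation theory for linear operators} (Springer, Berlin, 1966).

\bibitem[KP]{KP} P.~D.~Kirkman, J.~B.~Pendry, {\sl The statistics of the conductance of one-dimensional disordered chains}, J. Phys. C {\bf 17}, 5707--5728 (1984).

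\bibitem[Kog]{Kog} C.~Kogler, {\sl Local limit theorem for random walks on symmetric spaces}, arXiv:2211.11128.

\bibitem[MMZ]{MMZ} A.~D.~Mirlin, A.~M\"uller-Groeling, M.~R.~Zirnbauer, {\sl Conductance fluctuations of disordered wires: Fourier analysis on supersymmetric spaces}, Ann. Phys. {\bf 236}, 325--373 (1994).

\bibitem[MWGG]{MWGG} K.~A.~Muttalib, P.~W\"olfle, A.~Garc\'{\i}a-Mart\'{\i}n, V.~A.~Gopar, {\sl Non-analyticity in the distribution of conductances in quasi one dimensional wires}, Europhys. Lett. {\bf 61}, 95--101 (2003).

\bibitem[NPP]{NPP} E.~K.~Narayanan, A.~Pasquale, S.~Pusti, {\sl Asymptotics of Harish-Chandra expansions, bounded hypergeometric functions associated with root systems, and applications}, Adv. Math. {\bf 252}, 227--259 (2014).

\bibitem[NS]{NS} Yu.~V.~Nazarov, J.~J.~R.~Struben, {\sl Universal excess noise in resonant tunneling via strongly localized states}, Phys. Rev. B {\bf 53}, 15466--15468 (1996).

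\bibitem[Pap]{Pap} G.~C.~Papanicolaou, {\sl Wave propagation in a one-dimensional random medium}, SIAM J. Appl. Math. {\bf 21}, 13--18 (1971).

\bibitem[Pen]{Pen} J.~B.~Pendry, {\sl Symmetry and transport of waves in one-dimensional disordered systems}, Adv. Phys. {\bf 43}, 461--542 (1994).

\bibitem[PMP]{PMP} J.~B.~Pendry, A.~MacKinnon, A.~B.~Pr\^etre, {\sl Maximal fluctuations -- a new phenomenon in disordered systems}, Physica A {\bf 168}, 400--407 (1990).

\bibitem[PMR]{PMR} J.~B.~Pendry, A.~MacKinnon, P.~J.~Roberts, {\sl Universality classes and fluctuations in disordered systems}, Proc. R. Soc. Lond. A {\bf 437}, 67--83 (1992).

\bibitem[ST]{ST} L.~A.~B.~San~Martin, P.~A.~Tonelli, {\sl Semigroup actions on homogeneous spaces}, Semigroup Forum {\bf 50}, 59--88 (1995).

\bibitem[SB]{SB} H.~Schulz-Baldes, {\sl Rotation numbers for Jacobi matrices with matrix entries}, Math. Phys. Electron. J. {\bf 13} (2007).

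\bibitem[VV]{VV} B.~Valk\'o, B.~Vir\'ag, {\sl Random Schr\"odinger operators on long boxes, noise explosion and the GOE}, Trans. Amer. Math. Soc. {\bf 366}, 3709--3728 (2014).

\bibitem[YS]{YS} V.~A.~Yakubovich, V.~M.~Starzhinskii, {\sl Linear differential equations with periodic coefficients} (Wiley, New York, 1975).

\bibitem[Zir]{Zir} M.~R.~Zirnbauer, {\sl Super Fourier analysis and localization in disordered wires}, Phys. Rev. Lett. {\bf 69}, 1584--1587 (1992).

\end{thebibliography}

\end{document}
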